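\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\GL}{\mathrm{GL}_2^+(\R)}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1:}}

\begin{document}

\title{Affine Invariant Submanifolds with Two Thirds of the
Kontsevich-Zorich Spectrum Degenerate}
\author{Claude}
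\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an affine invariant submanifold in genus $g$ with fewer than
$(g-4)/3$ positive Kontsevich-Zorich exponents is either a Teichm\"uller curve
or a rank one locus of covers of a Teichm\"uller curve of genus at least two.
The stratum is arbitrary, and the constant $1/3$ is optimal. As a corollary, in
each genus all such submanifolds arise from finitely many Teichm\"uller curves.
\end{abstract}

\section{Introduction}

An affine invariant submanifold of a stratum of Abelian differentials in genus
$g$ has non-negative Kontsevich-Zorich exponents
$1=\lambda_1>\lambda_2\geq\cdots\geq\lambda_g\geq 0$. Their vanishing puts strong
restrictions on the submanifold. Aulicino \cite{Aul} proved that if
$\lambda_2=0$, then it is an arithmetic Teichm\"uller curve. We show that a
similar rigidity appears as soon as two thirds of the exponents, plus a constant,
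are zero.

\medskip\noindent\textbf{Theorem \ref{Main}.} \emph{Let $\cM$ be an affine
invariant submanifold in genus $g$ with $\lambda_{k+1}=\cdots=\lambda_g=0$, where
$g\geq 3k+5$. Then either $\cM$ is a Teichm\"uller curve, or $\cM$ has rank one
and there is a Teichm\"uller curve $\mathcal{C}$ of genus at least two and less
than $g$ such that every surface in $\cM$ is a translation cover of a surface in
$\mathcal{C}$.}

\medskip
In particular, in every stratum, an affine invariant submanifold of rank at least
two has at least $(g-4)/3$ positive exponents. The threshold is optimal up to the
additive constant: for infinitely many $k$ the conclusion fails in genus
$g=3k-2$ (Proposition \ref{Sharp}).

The case $\lambda_2=0$ is completely understood. By \cite{Mol}, \cite{Aul} and
\cite{AN}, the only examples are the Eierlegende Wollmilchsau and the
Ornithorynque. Apisa \cite{Api} classified the submanifolds whose number of
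positive exponents equals their rank, and \cite{ABN} classified those in genus
three with a zero exponent. Filip \cite{Fil} determined the number of zero
exponents in terms of the monodromy. For a general submanifold, the sum formula
of Eskin, Kontsevich and Zorich \cite{EKZ} yields about $g/6$ positive exponents,
and they discuss how far this may be from the truth. Theorem \ref{Main} replaces
$1/6$ by the optimal constant away from Teichm\"uller curves and their covers. As
in \cite{Aul}, rigidity leads to finiteness.

\medskip\noindent\textbf{Corollary \ref{Finite}.} \emph{For each $g$ there are
finitely many Teichm\"uller curves, of genera between $2$ and $g$, with the
following property. If an affine invariant submanifold in genus $g$ has fewer
than $(g-4)/3$ positive exponents, then each of its surfaces is a translation
cover, possibly of degree one, of a surface in one of these curves.}

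\medskip
One would like to show that $g\leq 3k+1$ for every affine invariant submanifold
with $k$ positive exponents. The Teichm\"uller curves $y^{6a}=x(x-1)(x-t)$ attain
this value \cite{EKZcyc}. We do not prove that bound. The two alternatives in
Theorem \ref{Main} are not excluded here, nor are they shown to be arithmetic.
For $k=1$ the theorem adds nothing to the known classification.

The proof has two parts. First, a deformation along which the period matrix moves
with rank at most $k$ is supported on fewer than $(2g-2)/3$ points. Supporting
divisors and their relation to the Clifford index are used in this way in
\cite{BGN} and \cite{CFP}, and the combination of Clifford indices with
Castelnuovo's bound appears in \cite{CM}. Second, such small supports define a
foliation of the universal curve. We take the Hessian of the flat coordinate
along its leaves, an analogue of the inflection divisor of a foliation
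\cite{Per}. If two independent cylinder twists are available, then near a cusp
the determinant of this Hessian has more zeros than its poles allow, unless one
combination of the twists only moves branch points of a cover.

\section{Preliminaries}\label{Prelim}

\head{Affine Invariant Submanifolds} We consider translation surfaces
$(X,\omega)$ of genus $g\geq2$, without marked points and of any area. The zeros
of $\omega$ are $p_1,\ldots,p_n$, of orders $m_1,\ldots,m_n$. By \cite{EM,EMM}, a
closed $\GL$-invariant subset of a stratum is a finite union of \emph{affine
invariant submanifolds} (AIS). An AIS $\cM$ is locally a linear subspace
$T\subset H^1(X,\{p_i\};\C)$ defined over $\R$. Its unit area locus carries an
ergodic $\SL$-invariant probability measure of full support. Let $p$ be the
projection to absolute cohomology. The \emph{rank} of $\cM$ is
$\frac12\dim p(T)$, and $\Rel=T\cap\ker p$. A \emph{Teichm\"uller curve} is an AIS
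of dimension two, or equivalently the orbit of a surface whose Veech group is a
lattice. A \emph{translation cover} $(X,\omega)\to(Y,\eta)$ is a holomorphic map
that pulls $\eta$ back to $\omega$.

\head{Rank Loci} Let $\cD_g(\leq k)$ be the closed set of surfaces at which the
derivative of the period matrix along the Teichm\"uller disc, that is, the second
fundamental form, has rank at most $k$. Filip \cite[Thm.~1.1]{Fil} proved that
this rank is bounded above by the number of positive exponents. Hence
\begin{equation}\label{Filip}
\lambda_{k+1}(\cM)=0\quad\Longrightarrow\quad\cM\subset\cD_g(\leq k).
\end{equation}

\head{Twist Spaces} Suppose that $(X,\omega)\in\cM$ is horizontally periodic,
with cylinders of circumferences $c_1,\ldots,c_N$. Let $\gamma_e^*$ be
intersection with the core curve of the $e$-th cylinder. Identify $v\in\C^N$ with
the class $\sum v_ec_e\gamma_e^*$, and put $\Tw=T\cap\C^N$. The surface can be
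chosen so that
\begin{equation}\label{Stable}
\Rel\subset\Tw,\qquad \dim p(\Tw)=\operatorname{rank}\cM .
\end{equation}
These are the cylindrically stable surfaces of \cite[\S8]{Wri}; see
\cite[Lem.~7.10]{AW} and \cite[\S2.1]{Api}. The subspace $\Tw\subset\C^N$ is
defined over $\mathbb{Q}$, because the closure of its real points in the torus
$\R^N/\Z^N$ of twists still consists of surfaces of $\cM$ (cf.\ \cite[\S3]{Wri}).
It contains the vector of moduli, which is tangent to the horocycle flow. So it
contains an integer vector $v_1$ with positive entries. We have $p(v_1)\neq0$,
since $\omega$ has a positive period on every core curve.

Keep the ribbon graphs of horizontal saddle connections fixed, and let the
$e$-th cylinder have a cross curve of period $c_et_e$, with
$\operatorname{Im}t_e>0$. The parameters $t$ that differ from the initial one by
an element of $\Tw$ form a convex domain $\cB$. It parametrizes a holomorphic
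family $(X_t,\omega_t)$ in $\cM$. All relative periods are affine functions of
$t$.

\head{Supporting Divisors} Let $X$ be a fiber of a holomorphic family of curves
over a disc. Let $K$ be its canonical bundle and $\cV$ the restriction to $X$ of
the cotangent bundle of the total space. The class of the extension
\[
0\to\cO\to\cV\to K\to0
\]
is the Kodaira-Spencer class $\xi\in H^1(X,T_X)$. The coboundary
$H^0(K)\to H^1(\cO)$ is the derivative of the period matrix. If it has rank at
most $k$, then
\begin{equation}\label{Sections}
h^0(\cV)\geq g+1-k .
\end{equation}
We say that $\xi$ is \emph{supported on} an effective divisor $D$ if it maps to
zero in $H^1(T_X(D))$. Equivalently, the coordinate vector field of the disc
lifts along $X$ to a meromorphic vector field with poles bounded by $D$. A line
subbundle of $\cV$ of degree $2g-2-\delta>0$ maps nontrivially to $K$, and its
annihilator gives such a lift with $\deg D=\delta$.

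If $\deg D<2g-2$, the classes supported on $D$ form a subspace of dimension
$\deg D$ that varies holomorphically with $(X,D)$. Therefore being supported on
some divisor of a given degree less than $2g-2$ is a closed condition.

\head{Two Classical Bounds} Suppose that a curve of genus $g$ maps birationally
to a nondegenerate curve of degree at most $d$ in $\mathbb{P}^r$, $r\geq2$.
Castelnuovo's bound \cite[Ch.~III]{ACGH} is
\begin{equation}\label{Cast}
g\leq\sum_{j\geq1}\max\bigl(0,\,d-1-j(r-1)\bigr).
\end{equation}
For a semistable bundle of slope $\mu$ on a curve of genus $\gamma$, the ratio of
$h^0$ to the rank is $0$ if $\mu<0$, and is $\mu-\gamma+1$ if $\mu>2\gamma-2$. If
$0\leq\mu\leq2\gamma-2$, it is at most $\mu/2+1$ by Clifford's theorem for
bundles \cite[Thm.~2.1]{BPGN}.

\section{Deformations of Small Rank}

This section concerns arbitrary families of curves.

\begin{lemma}\label{Porteous}
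If $h^0(\cV)=d+2$ with $d\geq2$, then $\cV$ has a line subbundle of degree at
least $d$.
\end{lemma}

\begin{proof}
Let $\cV^{[d]}$ be the bundle of rank $2d$ on the symmetric product $X_d$ whose
fiber at $D$ is $H^0(\cV|_D)$. If the lemma fails, then no nonzero section of
$\cV$ vanishes on a divisor of degree $d$. So $H^0(\cV)\otimes\cO$ is a subbundle
of $\cV^{[d]}$ with quotient of rank $d-2$, and
$c_{d-1}(\cV^{[d]})=c_d(\cV^{[d]})=0$.

Let $x$ and $\theta$ be the usual classes on $X_d$, with
$x^{d-i}\theta^i=i!\binom gi$. A line bundle $L$ has
$c(L^{[d]})=(1-x)^{d+g-1-\deg L}e^{\theta/(1-x)}$ \cite[Ch.~VIII, \S2]{ACGH}.
Multiplying these classes for $\cO$ and $K$ gives
$c(\cV^{[d]})=(1-x)^{2d}e^{2\theta/(1-x)}$. Hence, for $j\leq d$, the number
$a_j=c_j(\cV^{[d]})x^{d-j}$ is the coefficient of $y^j$ in
\[
f(y)=(1-y)^{2d}\Bigl(1+\frac{2y}{1-y}\Bigr)^g=(1-y)^{2d-g}(1+y)^g .
\]
The equation $(1-y^2)f'=(2g-2d-2dy)f$ gives
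\[
(j+1)a_{j+1}=(2g-2d)a_j+(j-1-2d)a_{j-1}.
\]
The last coefficient is nonzero for $1\leq j<d$. So $a_d=a_{d-1}=0$ would force
$a_0=0$, whereas $a_0=1$.
\end{proof}

\begin{proposition}\label{SmallSupport}
Let $k\geq1$ and $g\geq3k+5$. Consider a holomorphic family of genus $g$ curves
over a disc, along which the derivative of the period matrix has rank at most
$k$. Then every Kodaira-Spencer class of the family is supported on a divisor of
degree less than $(2g-2)/3$.
\end{proposition}

\begin{proof}
The conclusion is a closed condition, so we may discard countably many
parameters. Branched covers fall into countably many topological types, and each
type is parametrized by a complex manifold mapping to Teichm\"uller space.
Stratify the preimages of the disc in these manifolds, and discard the critical
values of the projections from the strata to the disc. For a remaining fiber $X$,
every branched cover $X\to Y$ extends to a family of covers over a neighborhood
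of the parameter.

Let $A\subset\cV$ be a line subbundle of maximal degree, and write
$\deg A=2g-2-\delta$. Assume for a contradiction that $3\delta\geq2g-2$. Let $H$
be $A$ if $\deg A\leq g-1$, and $K\otimes A^{-1}$ otherwise. Put $d=\deg H$ and
$r=h^0(H)-1$. In the first case $d\geq g-1-k$ by \eqref{Sections} and Lemma
\ref{Porteous}, and in the second case $d=\delta$. By Riemann-Roch,
$h^0(\cV)\leq h^0(H)+h^0(K\otimes H^{-1})=g+1-d+2r$. In both cases, therefore,
\begin{equation}\label{Numbers}
2k+3\leq d\leq g-1,\qquad d-2r\leq k .
\end{equation}
In particular $r\geq2$ and $4r\geq d+3$.

The map defined by $|H|$ factors as a cover $\pi\colon X\to Y$ of some degree
$\nu$, followed by a birational map from a smooth curve $Y$ of genus $\gamma$
onto a curve of degree $d_Y\leq d/\nu$. Since $d/4<r\leq d_Y$, we have
$\nu\leq3$.

\emph{The case $\nu=1$.} The terms of \eqref{Cast} with $j\geq4$ vanish. If
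$d\geq3r-2$, then $g\leq3(d-2r)+3\leq3k+3$. Otherwise
$g\leq\max(d-r,2d-3r+1)<d$. Both are impossible.

\emph{The cases $\nu=2,3$: common setup.} Here $2r>d_Y$, so the linear series on
$Y$ is nonspecial by Clifford's theorem. Thus
\begin{equation}\label{Nonspecial}
r+\gamma\leq d/\nu,\qquad k\geq(1-2/\nu)d+2\gamma .
\end{equation}
Since $\pi$ extends to a family, pullback and trace of $1$-forms on the total
spaces give a splitting $\pi_*\cV=\cV_Y\oplus\cP$. Here $\cV_Y$ is the analogue
of $\cV$ for $Y$, so $h^0(\cV_Y)\leq\gamma+1$.

The bundles $\cV$ and $\cV_Y$ have rank two and canonical determinant. By
duality for $\pi$, both $\pi_*\cV$ and $\cV_Y$ are isomorphic to their Serre
duals. Hence the $2\nu-2$ Harder-Narasimhan slopes of $\cP$, counted with
multiplicity, are symmetric about $\gamma-1$. Let
$\mu_1\geq\cdots\geq\mu_{\nu-1}$ be the upper half of them. Pairing $\mu_i$ with
$2\gamma-2-\mu_i$, the bounds of Section \ref{Prelim} give
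\begin{equation}\label{Push}
g+1-k\leq\gamma+1+\sum_{i=1}^{\nu-1}\max(\gamma+1,\ \mu_i-\gamma+1).
\end{equation}
The pullback of the top Harder-Narasimhan piece of $\cP$ is semistable and maps
nontrivially to $\cV$. Therefore
$\nu\mu_1\leq\max(\deg A,g-1)\leq\frac43(g-1)$.

\emph{The case $\nu=2$.} We have $2\gamma\leq k$, so \eqref{Push} gives
$g+1-k\leq\max(k+2,\frac23(g-1)+2)$. Thus $g\leq3k+1$, a contradiction.

\emph{The case $\nu=3$.} By \eqref{Numbers} and \eqref{Nonspecial},
$\gamma\leq k/6$. If $\mu_2\leq2\gamma$, then \eqref{Push} gives
\[
g+1-k\leq\max\bigl(3\gamma+3,\ \gamma+3+\tfrac49(g-1)\bigr),
\]
whence $g<3k+3$. So $\mu_2>2\gamma$, and \eqref{Push} reads
$g+1-k\leq\mu_1+\mu_2-\gamma+3$. If $3(\mu_1+\mu_2)\leq2g-2$, this gives
$g\leq3k+4$. So $3(\mu_1+\mu_2)>2g-2$.

Let $\cP'\subset\cP$ be the rank two step of the Harder-Narasimhan filtration,
with slopes $\mu_1,\mu_2$. The other slopes are negative, so
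$H^0(\cP)=H^0(\cP')$. As $\deg\pi^*\cP'>\deg\cV$, the map $\pi^*\cP'\to\cV$ has
image in a line subbundle, whose degree is at least $3\mu_1>g-1$. A destabilizing
line subbundle is unique, so this one is $A$. Thus $H=K\otimes A^{-1}$ and
\[
g+1-k\leq h^0(\cV_Y)+h^0(A)\leq(\gamma+1)+(g-d+r).
\]
By \eqref{Nonspecial} we get $d\leq k+d/3$, contradicting \eqref{Numbers}.
\end{proof}

\section{The Vector Fields $\cL_v$}\label{Lifts}

In this section and the next, $\cM\subset\cD_g(\leq k)$ is an AIS and
$g\geq3k+5$. We fix a family $\cB$ satisfying \eqref{Stable}. For $v\in\Tw$, let
$\partial_v$ be the corresponding constant vector field on $\cB$.

\subsection{A Foliation of the Universal Curve}

\begin{lemma}\label{Lift}
For all $t\in\cB$ and $v\in\Tw$, the field $\partial_v$ has a unique meromorphic
lift $\cL_v$ along $X_t$ with fewer than $(2g-2)/3$ poles. It depends linearly on
$v$.
\end{lemma}

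\begin{proof}
The minors of size $k+1$ of the derivative of the period matrix at $t$ in the
direction $v$ are holomorphic in $(t,v)$. The direction $v=\operatorname{Im}t$ is
that of the horocycle flow, so the minors vanish on $\{v=\operatorname{Im}t\}$.
This is a totally real submanifold of maximal dimension, so they vanish
identically. Proposition \ref{SmallSupport}, applied to the line through $t$ in
the direction $v$, gives the lift.

A nonzero meromorphic vector field on $X_t$ has at least $2g-2$ poles. The
difference of two lifts as in the statement has fewer, and so does
$\cL_{v+v'}-\cL_v-\cL_{v'}$. This proves uniqueness and linearity.
\end{proof}

The lifts are algebraic in the following sense. Over the moduli space of curves
with level three structure, the tangent vectors supported on fewer than
$(2g-2)/3$ points form an algebraic set. By uniqueness, this set is a finite
union of locally closed pieces, over each of which the lift is a rational vector
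field. So $\cL_v$ is a meromorphic vector field on the total space of any
subfamily that we consider. It stays meromorphic on a partial compactification,
provided that the classifying map extends meromorphically.

A \emph{slice} is the intersection of $\cB$ with an affine subspace, possibly all
of $\cB$. Fix a slice, and let $v,v'$ denote vectors tangent to it. On a general
fiber over the slice, let $D$ be the smallest divisor bounding the poles of all
the $\cL_v$, and let $\delta=\deg D$. By linearity, $D$ is the polar divisor of
$\cL_v$ for generic $v$. Hence
\begin{equation}\label{Small}
3\delta<2g-2 .
\end{equation}

\head{Local Coordinates} At a point of a general fiber, let $m\geq0$ be the order
of $\omega$ and $d\geq0$ the multiplicity of $D$. Choose a fiber coordinate $w$
so that the zero of $\omega$ or the point of $D$ in question stays at $w=0$ on
nearby fibers. Let $z$ be a flat coordinate, measured from one of the zeros. If
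$m>0$, we take $z=w^{m+1}$. Write
\[
\cL_v=\partial_v+\psi_v\partial_w ,
\]
so that $\psi_v$ has a pole of order at most $d$ along $w=0$. A prime denotes
$\partial_w$.

The bracket $[\cL_v,\cL_{v'}]$ is tangent to the fibers and has poles of order at
most $2d+1\leq3d$ at the points of $D$. By \eqref{Small} it vanishes:
\begin{equation}\label{Commute}
\partial_v\psi_{v'}-\partial_{v'}\psi_v=\psi_{v'}\psi_v'-\psi_v\psi_{v'}' .
\end{equation}

\subsection{The Hessian of the Flat Coordinate}

Define
\[
\zeta_v=\cL_vz,\qquad u_{vv'}=\cL_v\cL_{v'}z .
\]
Two flat coordinates differ by a relative period, which is an affine function of
$t$. Therefore $\zeta_v$ is defined up to additive constants, and on each fiber
$d\zeta_v$ is a meromorphic form without residues in the class $p(v)$. For the
same reason $u_{vv'}$ is a globally defined meromorphic function. It is symmetric
in $v,v'$ by \eqref{Commute}.

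\begin{lemma}\label{Hessian}
On a slice of dimension two with basis $v_1,v_2$, write $u_{ab}=u_{v_av_b}$ and
$\Delta=u_{11}u_{22}-u_{12}^2$. If $\Delta\not\equiv0$, then on a general fiber
\[
\operatorname{div}\Delta+4D\ \geq\ \sum_{i=1}^n(2m_i-1)p_i .
\]
\end{lemma}

\begin{proof}
Regard $z$ as a function of $w$ and the parameters. Then
\[
u_{ab}=z''\psi_a\psi_b+z'\psi_a\psi_b'
+\bigl(z'\partial_a\psi_b+\psi_a\partial_bz'+\psi_b\partial_az'
+\partial_a\partial_bz\bigr).
\]
The expression in parentheses has order at least $m-d$ in $w$; when $m>0$, only
its first term is present. We claim that
\begin{equation}\label{RankOne}
u_{ab}=\kappa\,\psi_a\psi_b+O(w^{m-d}),\qquad\kappa=O(w^{m-1}).
\end{equation}
If $d=0$, take $\kappa=z''$. If $d>0$, we may assume that $\psi_1$ has a pole of
order exactly $d$. By \eqref{Commute}, $\psi_1\psi_b'-\psi_b\psi_1'=O(w^{-d})$.
Multiplying by the holomorphic function $\psi_a/\psi_1$ shows that
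$\kappa=z''+z'\psi_1'/\psi_1$ works.

The first term of \eqref{RankOne} is a matrix of rank at most one, with entries
of order at least $m-1-2d$. So $\Delta$ has order at least $2m-1-3d$, and
$\operatorname{div}\Delta+4D$ has multiplicity at least $2m-1+d$. At points with
$m=d=0$, the function $\Delta$ is holomorphic.
\end{proof}

\section{Proof of the Main Theorem}

The remaining ingredient is the following proposition. We first deduce the
theorem from it, and then prove it in Section \ref{PropProof}.

\begin{proposition}\label{Key}
Let $v_1,v_2\in\Tw$ be linearly independent integer vectors, where $v_1$ has
positive entries. Consider any slice parallel to their span. Then there is a
nonzero $v$ in this span such that $d\zeta_v=0$ on the general fiber over the
slice.
\end{proposition}

\begin{theorem}\label{Main}
Let $g\geq3k+5$, and let $\cM$ be an AIS in genus $g$ with $\lambda_{k+1}=0$, or
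more generally with $\cM\subset\cD_g(\leq k)$. Then either $\cM$ is a
Teichm\"uller curve, or $\cM$ has rank one and there is a Teichm\"uller curve
$\mathcal{C}$ of genus at least two and less than $g$ such that every surface in
$\cM$ is a translation cover of a surface in $\mathcal{C}$.
\end{theorem}

\begin{proof}
By \eqref{Filip} we may use Section \ref{Lifts}. Assume that $\cM$ is not a
Teichm\"uller curve, so that $\dim\Tw\geq2$ by \eqref{Stable}. Fix a positive
integer vector $v_1\in\Tw$.

\emph{The rank is one.} The vector $v$ in Proposition \ref{Key} satisfies
$p(v)=[d\zeta_v]=0$. Since $p(v_1)\neq0$, we get $p(v_2)\in\C\,p(v_1)$ for every
integer $v_2\in\Tw$. By \eqref{Stable}, $\cM$ has rank one and $\Rel\neq0$. The
line $\C v$ is the intersection of $\Rel$ with the span of $v_1,v_2$, so it does
not depend on the slice. As $v_2$ varies, these lines span $\Rel$. By linearity,
$d\zeta_v=0$ on the general fiber over $\cB$ for all $v\in\Rel$.

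\emph{Construction of the cover.} We now work over $\cB$ near a general parameter
$t$, and write $\zeta=\zeta_{v_1}$ and $\psi=\psi_{v_1}$. By \eqref{Small} there
is a zero at which $m>d$. Use the coordinate $z=w^{m+1}$ there. For $v\in\Rel$,
the function $\zeta_v=z'\psi_v$ is constant on the fiber and vanishes at $w=0$.
So $\zeta_v=\psi_v=0$, and
\[
\partial_v\zeta=\cL_v\cL_{v_1}z=\cL_{v_1}\zeta_v=0 .
\]
Thus the germ at this zero of the meromorphic function $\phi=d\zeta/\omega$ does
not change when $t$ moves in the directions of $\Rel$.

The class of $d\zeta$ is real and nonzero, so $d\zeta$ is not holomorphic. In
particular $\phi$ is not constant. Let $Y$ be the curve whose function field is
the subfield of $\C(X_t)$ generated by
$\phi,\partial_z\phi,\partial_z^2\phi,\ldots$. The form
$\omega=d\phi/\partial_z\phi$ is the pullback of a form $\eta$ on $Y$, which is
necessarily holomorphic. The pair $(Y,\eta)$ is determined by the germ of $\phi$
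as a function of $z$. Hence $X_{t+v}$ covers the same surface $(Y,\eta)$ for all
small $v\in\Rel$. The degree $\nu$ is the ratio of the areas, so it is constant.
We have $\nu\geq2$, because these surfaces are not all isomorphic.

\emph{The genus of $Y$ is at least two.} Put $u=\cL_{v_1}\zeta$. The function
$\zeta$ has a pole. The field $\cL_{v_1}$ has a pole at the same point and so
increases its order. Hence $u\not\equiv0$. In local coordinates $u$ has order at
least $m-1-2d$, so $\operatorname{div}u+3D$ is effective.

Suppose that $Y$ is a torus. Near each zero, $\zeta$ is then a function of
$z=w^{m+1}$. So the order of $\psi=\zeta/z'$ is congruent to $1$ modulo $m+1$,
and is not zero. If $\psi$ vanishes at the zero, then
$u=\partial_{v_1}\zeta+\psi\zeta'$ has order at least $m+1$. If $\psi$ has a
pole, then $d\geq1$, and $\operatorname{div}u+3D$ has multiplicity at least
$m-1+d\geq m$. Summing over the zeros gives $3\delta\geq2g-2$, which contradicts
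\eqref{Small}. So $Y$ has genus at least two, and less than $g$ since $\nu\geq2$.

\emph{The orbit of $Y$ is a Teichm\"uller curve.} Let $\mathcal{C}$ be the
$\GL$-orbit of $(Y,\eta)$, and let $\mathcal{E}\subset\cM$ be the set of degree
$\nu$ translation covers of surfaces in $\mathcal{C}$. This set is invariant. It
has nonempty interior, because in rank one $T$ is spanned by $\Rel$ and the
tangent space of the orbit. So it has full measure and is dense.

By de Franchis's theorem, a surface has finitely many quotients of genus at least
two. Distribute the mass of each unit area surface in $\mathcal{E}$ equally among
its degree $\nu$ quotients in $\mathcal{C}$. This gives a finite invariant
measure on an $\SL$-orbit in $\mathcal{C}$. Hence the Veech group of $(Y,\eta)$
is a lattice, and $\mathcal{C}$ is a Teichm\"uller curve.

Finally, a saddle connection on a quotient lifts to a union of saddle connections
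of the same total length. So the quotients of a convergent sequence in
$\mathcal{E}$ stay in a compact part of $\mathcal{C}$, and a subsequence of the
covers converges. Thus $\mathcal{E}$ is closed, and $\mathcal{E}=\cM$.
\end{proof}

\begin{corollary}\label{Finite}
For each $g$ there are finitely many Teichm\"uller curves, of genera between $2$
and $g$, with the following property. If an AIS in genus $g$ has fewer than
$(g-4)/3$ positive exponents, then each of its surfaces is a translation cover,
possibly of degree one, of a surface in one of these curves.
\end{corollary}

\begin{proof}
Let $k=\lfloor(g-5)/3\rfloor$; there is nothing to prove unless $k\geq1$. In each
of the finitely many strata, the surfaces whose whole orbit lies in
$\cD_g(\leq k)$ form a closed invariant set. By \eqref{Filip}, it contains every
AIS in question. It is a finite union of AIS by \cite{EMM}, and Theorem
\ref{Main} applies to each of them.
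\end{proof}

\subsection{Proof of Proposition \ref{Key}}\label{PropProof}

\subsubsection{The Degeneration}

After rescaling, assume that $v_1,v_2\in3\Z^N$. Write the points of the slice as
$t=t^0+\tau_1v_1+\tau_2v_2$, and put $q=e^{2\pi i\tau_1}$ and
$\sigma=e^{2\pi i\tau_2}$. We take $q$ small and $\sigma$ in an annulus around
the unit circle.

On the $e$-th cylinder, let $s=e^{2\pi iz/c_e}$, with $z$ measured from the
bottom. Let $\tilde s=e^{-2\pi i\tilde z/c_e}$, with $\tilde z$ measured from the
top. The gluing is $s\tilde s=e^{2\pi it_e}$, and the right side is a constant
times $q^{v_{1,e}}\sigma^{v_{2,e}}$. So the family is parametrized by
$(q,\sigma)$, and it extends across $q=0$ as a family of stable curves. The
components at $q=0$ are the ribbon graphs with half-infinite cylinders attached.
The monodromy is trivial modulo three, so the lifts extend meromorphically across
$q=0$.

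Let $\cL_1,\cL_2$ be the lifts of $\partial_1=q\partial_q$ and
$\partial_2=\sigma\partial_\sigma$. Near a zero $p_i$ we have
$\cL_a=\partial_a+\psi_a\partial_w$, with $z=w^{m_i+1}$. Each $\psi_a$ has a
Laurent expansion in $q$. Its coefficients are meromorphic in $(w,\sigma)$, and
single-valued in $\sigma$ on the annulus.

\begin{definition}
The zero $p_i$ is \emph{quiet} if both $\psi_1$ and $\psi_2$ have positive order
in $q$.
\end{definition}

\subsubsection{Zeros That Are Not Quiet}

\begin{lemma}\label{Loud}
The orders of the zeros that are not quiet add up to at most $\delta$.
\end{lemma}

\begin{proof}
Fix a generic $\sigma$ and a generic $v$ in the span of $v_1,v_2$. Then
$p(v)\neq0$, and $\psi_v$ has order at most zero in $q$ at each zero that is not
quiet. Cut the surface along one horizontal circle in each cylinder. Each piece
contains one ribbon graph. Measuring $z$ from that ribbon graph makes $\zeta_v$ a
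single-valued nonconstant function on the piece. The two determinations along the
$e$-th circle differ by the constant $c_ev_e$.

Choose small disjoint discs around the zeros that are not quiet, and $c>0$, such
that $|\zeta_v|\geq c$ on their boundaries for all small $q$.

On each component of the stable curve, $\zeta_v$ converges as $q\to0$, locally
uniformly off a finite set. The limit is a meromorphic function or the constant
$\infty$. Let $\ell_e\in\mathbb{P}^1$ be the value of the limit at the point
$s=0$ of the $e$-th cylinder. Choose $b$ with $0<|b|<c$ that differs from all the
numbers $\ell_e$ and $\ell_e\pm c_ev_e$. Then take the cutting circles to be
$|s|=\varepsilon$ with $\varepsilon$ small, and finally take $q$ small and
general. On the $e$-th circle, $\zeta_v$ is now as close to $\ell_e$ as we
please.

If $\ell_e$ is finite, both determinations of $\zeta_v-b$ have winding number
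zero along this circle. If $\ell_e=\infty$, their winding numbers agree, and the
circle occurs with opposite orientations on its two sides. By the argument
principle, the total number of solutions of $\zeta_v=b$ on the pieces equals the
total number of poles of $\zeta_v$.

Let $e_i$ be the minimum of $m_i$ and the multiplicity of $D$ at $p_i$. Since
$\zeta_v=z'\psi_v$ near $p_i$, the number of poles is at most $\delta-\sum e_i$.
Moreover $\zeta_v$ has at least $m_i-e_i$ zeros in the disc around $p_i$. If
$p_i$ is not quiet, then $|\zeta_v|>|b|$ on the boundary of this disc, so
$\zeta_v$ takes the value $b$ equally often inside. Therefore the sum of
$m_i-e_i$ over the zeros that are not quiet is at most $\delta-\sum e_i$.
\end{proof}

\subsubsection{Quiet Zeros}

We form $u_{ab}$ and $\Delta$ from $\cL_1,\cL_2$; this only changes $\Delta$ by a
constant factor.

\begin{lemma}\label{Quiet}
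Let $p_i$ be quiet, and assume that no nonzero constant combination of
$\psi_1,\psi_2$ vanishes identically. Then $\Delta\not\equiv0$. The leading
coefficient of $\Delta$ in $q$ is $(z')^2$ times a polynomial in the coefficients
of $\psi_1,\psi_2$ and their $\partial_2$-derivatives.
\end{lemma}

\begin{proof}
For any $v,v'$ in the span we have
\begin{equation}\label{Linear}
u_{vv'}=z'\partial_v\psi_{v'}+\bigl(z'\psi_v\psi_{v'}'+z''\psi_v\psi_{v'}\bigr).
\end{equation}
The order in $q$ of the expression in parentheses is at least the sum of the
orders of $\psi_v$ and $\psi_{v'}$. Write $\psi_a=q^jf_a+O(q^{j+1})$, where
$j\geq1$ and $(f_1,f_2)\neq0$. The terms of order $j$ in \eqref{Commute} give
$jf_2=\partial_2f_1$. Hence $f_1\neq0$, and by \eqref{Linear}
\[
\Delta=q^{2j}(z')^2\bigl(jf_1\partial_2f_2-j^2f_2^2\bigr)+O(q^{2j+1}).
\]
The expression in parentheses equals $jf_1^2\,\partial_2(f_2/f_1)$. If it is
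nonzero, we are done.

Otherwise $\lambda=f_2/f_1$ is independent of $\sigma$, and
$\sigma\partial_\sigma f_1=j\lambda f_1$. Since $f_1$ is single-valued in
$\sigma$, the function $j\lambda$ takes integer values. So $\lambda$ is a
constant. Put $\partial_v=\partial_2-\lambda\partial_1$. By assumption
$\psi_v=\psi_2-\lambda\psi_1$ is not zero, so $\psi_v=q^lf+O(q^{l+1})$ with $l>j$
and $f\neq0$.

On coefficients of $q^l$, the derivation $\partial_v$ acts as
$E=\sigma\partial_\sigma-\lambda l$. Let $h$ be the coefficient of $q^l$ in
$\psi_1$. The terms of order $l$ in \eqref{Commute}, for the pair
$\partial_1,\partial_v$, give $lf=Eh$. If $Ef=0$, then $E^2h=0$, so
\[
h=\sigma^{\lambda l}\bigl(\alpha(w)+\beta(w)\log\sigma\bigr).
\]
As $h$ is single-valued, $\beta=0$. Then $f=0$, which is false. Hence $Ef\neq0$.
Finally $u_{1v}=O(q^l)$ by \eqref{Linear}, and therefore
\[
\Delta=u_{11}u_{vv}-u_{1v}^2=q^{j+l}(z')^2\,jf_1\,Ef+O(q^{j+l+1}).\qedhere
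\]
\end{proof}

\subsubsection{Proof of the Proposition}

\begin{proof}[Proof of Proposition \ref{Key}]
If $\psi_v\equiv0$ near some zero, with $v\neq0$, then $\zeta_v=0$ there. By
analytic continuation $d\zeta_v=0$ on the general fiber over the slice, as
required. Assume that this does not happen. By Lemma \ref{Loud} and
\eqref{Small}, a quiet zero exists. So $\Delta\not\equiv0$ by Lemma \ref{Quiet}.

Fix a generic $\sigma$ and small disjoint discs around all the zeros. Call a zero
\emph{good} if it is quiet and no point of $D$ tends to it as $q\to0$. By Lemma
\ref{Loud}, at most $\delta$ zeros are not quiet. At most $\delta$ zeros are
limits of points of $D$. So at most $2\delta$ zeros are not good.

At a good zero $p_i$, the functions $\psi_1,\psi_2$ are holomorphic near $w=q=0$,
and so are $\Delta$ and all the coefficients in Lemma \ref{Quiet}. By that lemma,
the leading coefficient of $\Delta$ is divisible by $(z')^2$, so it vanishes to
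order at least $2m_i$ at $w=0$. By Hurwitz's theorem, $\Delta$ has at least
$2m_i$ zeros in the disc around $p_i$ for small $q$.

Now consider the divisor $\operatorname{div}\Delta+4D$ on a general fiber with
$q$ small. It has degree $4\delta$. By Lemma \ref{Hessian}, it is effective and
has multiplicity at least $2m_i-1$ at every $p_i$. Its degree in the disc around
a good zero is at least $2m_i$. Hence
\[
4\delta\geq2(2g-2)-2\delta .
\]
This says $3\delta\geq2g-2$, which contradicts \eqref{Small}.
\end{proof}

\section{Sharpness}

\begin{proposition}\label{Sharp}
For every prime $k\geq7$ there is an AIS in genus $g=3k-2$ with
$\lambda_{k+1}=0$ that satisfies neither conclusion of Theorem \ref{Main}.
\end{proposition}

\begin{proof}
For distinct $x_1,\ldots,x_4\in\C$, consider
\[
X\colon\ y^{2k}=\prod_{i=1}^4(x-x_i),\qquad\omega\in\C^*\,\frac{dx}{y^k}.
\]
The surface $X$ is a cyclic cover of degree $k$ of the torus with coordinates
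$(x,y^k)$. It is totally ramified over the four $2$-torsion points and over the
pair of opposite points above $x=\infty$. This pair moves freely, so the surfaces
form an AIS $\cM$ of dimension three. There are six zeros, each of cone angle
$2\pi k$, and $g=3k-2$.

For $0<j<2k$, the holomorphic forms in the $j$-th eigenspace of the deck group
are spanned by the $x^i\,dx/y^j$ with $0\leq i<2j/k-1$. So the Hermitian
intersection form on the eigenspace has signature $(1,1)$ for $j=k$. The other
eigenspaces form $(k-1)/2$ conjugate pairs of signatures $(0,3),(3,0)$ and
$(k-1)/2$ conjugate pairs of signatures $(1,2),(2,1)$. A flat subbundle of
signature $(a,b)$ has at most $\min(a,b)$ positive exponents \cite{FMZ}. Hence
$\cM$ has at most $1+(k-1)=k$ positive exponents.

Suppose that $(X,\omega)\in\cM$ is a translation cover, of degree $\nu$, of a
surface $Y$ of genus at least two. Since $k$ is prime, each zero of $\omega$ is
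either unramified over a zero of $Y$ or ramified with index $k$ over a regular
point. The preimage of a zero of $Y$ therefore consists of $\nu$ distinct zeros
of $\omega$. So $\nu\leq6<k$, and the cover is unramified. If $Y$ lay on a
Teichm\"uller curve, so would $X$. This fails for a surface with dense orbit in
$\cM$.
\end{proof}

\end{document}
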